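\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{caveat}[theorem]{Caveat}
\newtheorem{notation}[theorem]{Notation}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\cP{\mathcal{P}}
\def\Flk{\mathcal{F}\mathrm{lk}}
\def\Sei{\mathcal{S}\mathrm{ei}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\tr}{tr}
\begin{document}
\begin{center}
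{\Large The classification of boundary links\\ up to boundary cobordism}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace*{2ex}

\begin{abstract}
We give a complete, computable invariant for boundary cobordism of
$(2q-1)$-dimensional $\mu$-component boundary links ($q\geq2$). Boundary
cobordism is therefore decidable in every dimension greater than one.

Sheiham classified such links when each is equipped with a homomorphism to the
free group $F_\mu$. To forget the homomorphism one must determine the orbits of
an infinite group of automorphisms of $F_\mu$ on an infinitely generated Witt
group. We prove that the rank of a Witt class obeys a peak reduction theorem,
like the length of a word in Whitehead's theory. We then prove, using heights of
twisted Alexander polynomials, that an orbit contains only finitely many classes
of bounded rank. It follows that the orbit problem is solvable and that all
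stabilizers are finitely presented. For $q\geq3$ one can also compute the least
middle Betti number of a Seifert surface in a boundary cobordism class.
\end{abstract}

\section{Introduction}
Sheiham~\cite{She03,She06} found complete cobordism invariants for
high-dimensional boundary links with a chosen cobordism class of Seifert
surfaces. In this paper we classify the links themselves, with no such choice.

\subsection{Background}
A \emph{link} $L$ consists of $\mu$ disjoint, ordered, oriented $n$-spheres in
$S^{n+2}$. We follow the conventions of~\cite{She06} on categories of manifolds.
If the components bound disjoint oriented $(n+1)$-manifolds then $L$ is a
\emph{boundary link}, and these manifolds form a \emph{Seifert surface}. Let
$F=F_\mu$ be the free group on $z_1,\dots,z_\mu$. A Seifert surface determines a
homomorphism $\theta:\pi_1(S^{n+2}\setminus L)\to F$ which takes suitable
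meridians to $z_1,\dots,z_\mu$, and the pair $(L,\theta)$ is an
\emph{$F_\mu$-link}. There are two cobordism relations to consider.
\begin{itemize}
\item Two boundary links are \emph{boundary cobordant} if they are joined by a
concordance in $S^{n+2}\times[0,1]$ whose components, together with some Seifert
surfaces at the ends, bound disjoint $(n+2)$-manifolds. The set of classes is
denoted $\mathcal B(n,\mu)$.
\item Two $F_\mu$-links are \emph{cobordant} if they are joined by a concordance
over whose complement the two given homomorphisms extend, up to inner
automorphism. For $n\geq2$ the classes form an abelian group $C_n(F_\mu)$.
\end{itemize}
Let $A_\mu\subset\Out(F)$ be the group of outer automorphisms which send each
$z_i$ to a conjugate of itself. It acts on $C_n(F_\mu)$ by changing $\theta$.
Cappell and Shaneson~\cite{CS80} (see also Ko~\cite{Ko87}) showed that
\begin{equation}\label{orbits}
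\mathcal B(n,\mu)=C_n(F_\mu)/A_\mu,
\end{equation}
and that $C_n(F_\mu)=0$ when $n$ is even.

Suppose $n=2q-1$ with $q\geq2$. Levine~\cite{Lev69,Lev69B} computed the knot
cobordism group $C_n(F_1)$. For general $\mu$, the group $C_n(F_\mu)$ was
expressed in terms of Seifert forms by Ko~\cite{Ko87} and Mio~\cite{Mio87}, and
in terms of linking forms by Duval~\cite{Duv86}. Sheiham~\cite{She03,She06}
determined its isomorphism class and gave an algorithm to decide whether two of
its elements are equal.

The groups $A_1$ and $A_2$ are trivial, so these results settle boundary
cobordism for $\mu\leq2$. For $\mu\geq3$ the group $A_\mu$ is infinite. Ko
computed the action of its generators on Seifert matrices and showed that the
action is non-trivial; see~\cite[\S1]{Fri05} for a summary. Sheiham's invariants
are indexed by simple modules, and $A_\mu$ permutes these modules and changes
their dimensions. The invariants therefore do not pass to the
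quotient~(\ref{orbits}). To compare two boundary links by means of them would
take infinitely many tests, one for each element of $A_\mu$. To our knowledge no
finite procedure has been given for any $\mu\geq3$.

\subsection{Overview}
Our main result is the following.

\begin{theorem}\label{main}
Let $q\geq2$. There is an algorithm which decides whether two
$(2q-1)$-dimensional boundary links are boundary cobordant. Its input is a
Seifert matrix for each link, taken with respect to arbitrary Seifert surfaces.
\end{theorem}

The algorithm computes a complete invariant. An $F_\mu$-link has a class
$\xi(L,\theta)$ in the Witt group $W$ of rational Seifert forms, and $\Out(F)$
acts on $W$. The \emph{rank} $\|\xi\|$ of $\xi\in W$ is the least dimension of a
Seifert form representing $\xi$. Let
\[
\Min(L)=\{\text{classes of least rank in the $A_\mu$-orbit of }\xi(L,\theta)\}.
\]
This set does not depend on $\theta$. If $i\notin J\subset\{1,\dots,\mu\}$, the
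\emph{partial conjugation} $\tau_{i,J}$ is the automorphism which sends $z_j$ to
$z_iz_jz_i^{-1}$ for $j\in J$ and fixes the other generators.

\begin{theorem}\label{invariant}
Let $L$ and $L'$ be $(2q-1)$-dimensional $\mu$-component boundary links, where
$q\geq2$.
\begin{enumerate}
\item The set $\Min(L)$ is finite and computable. If $L$ and $L'$ are boundary
cobordant then $\Min(L)=\Min(L')$. Otherwise these sets are disjoint.
\item If $\xi(L,\theta)\notin\Min(L)$ then some partial conjugation lowers its
rank. Any two elements of $\Min(L)$ are joined within $\Min(L)$ by a sequence of
partial conjugations.
\item If $q\geq3$, the rank of the elements of $\Min(L)$ is the least $q$th Betti
number of a Seifert surface of a link boundary cobordant to $L$.
\end{enumerate}
\end{theorem}

The central point is a finiteness theorem, which holds for the whole automorphism
group. It is not a matter of counting, since infinitely many Witt classes can
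have the same rank, even among the classes of knots.

\begin{theorem}\label{finite}
For every $\xi\in W$ and every integer $N$, the $\Out(F)$-orbit of $\xi$ contains
only finitely many classes of rank at most $N$.
\end{theorem}

There are three steps in the proof.
\begin{enumerate}
\item \emph{Peak reduction.} The change in rank under a Whitehead automorphism is
governed by a submodular function, the dimension of an intersection of two
subspaces. Hence any two classes in an orbit can be joined by Whitehead
automorphisms without exceeding the larger of their ranks.
\item \emph{Heights.} A twisted Alexander polynomial is a function on
$\Hom(F,U(d))$. Automorphisms of $F$ permute this compact space, so they preserve
the maximum modulus of the polynomial. The rank bounds its degree. Only finitely
many polynomials can then occur, and hence only finitely many semi-simple
modules.
\item \emph{Forms on a fixed module.} By the first two steps the stabilizer of
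such a module is finitely generated. A subgroup of finite index moves the
hermitian form through an abelian group of exponent two, so the form has finite
orbit.
\end{enumerate}

The same method solves the orbit problem for $\Out(F)$ acting on $W$, and for the
subgroup fixing any finite list of conjugacy classes (Theorem~\ref{general}).
The latter problem arises for homology boundary links. We also describe the
fibres of the map $C_{2q-1}(F_\mu)\to\mathcal B(2q-1,\mu)$. Outside the obvious
exceptions they are all infinite.

\begin{theorem}\label{structure}
Let $q\geq2$ and $\mu\geq3$, and let $[L,\theta]\in C_{2q-1}(F_\mu)$.
\begin{enumerate}
\item The stabilizer of $[L,\theta]$ in $A_\mu$ is finitely presented.
\item If $L$ is boundary cobordant to the split union of its components then
$[L,\theta]$ is fixed by $A_\mu$. Otherwise its orbit is infinite.
\end{enumerate}
\end{theorem}

When $q=1$ the set $\Min(L)$ is still a computable boundary cobordism invariant,
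but it is not complete. We do not treat ordinary link concordance.

The first step is modelled on Whitehead's theorem for words~\cite{Whi36} and
Gersten's extension to subgroups~\cite{Ger84}. Its combinatorial part follows
Higgins and Lyndon~\cite{HL74}, in the language of graphs due to Culler and
Vogtmann~\cite{CV86}. Part 1 of Theorem~\ref{structure} adapts an argument of
McCool~\cite{McC75}. Our reduced pencils are a linear version of Stallings' core
graphs~\cite{Sta83}, and for link modules they amount to Farber's minimal
lattices~\cite{Far91}. Submodular functions on core graphs are used for a
different purpose in~\cite{ST26}. The determinants in the second step appear in
work of Levine~\cite{Lev07}. That traces or determinants detect semi-simple
modules is also known; compare Farber~\cite{Far92} and Klep and
Vol\v ci\v c~\cite{KV17}. The peak reduction theorem for modules and Witt
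classes, and the use of heights to control an orbit, appear to be new.

The paper is arranged as follows. Section~\ref{s:forms} states the results we
need from the literature. Section~\ref{s:pencils} defines the length of a module
with respect to any basis of $F$. The three steps are carried out in
Section~\ref{s:finite}. Theorems~\ref{main} and~\ref{invariant} are proved in
Section~\ref{s:class}, and Theorem~\ref{structure} in Section~\ref{s:structure}.
We assume from now on that $\mu\geq2$.

\section{Seifert and Blanchfield-Duval forms}\label{s:forms}
\subsection{Modules and forms}
Let $R=\Q[F]$, with involution $g\mapsto g^{-1}$ and augmentation
$\epsilon:R\to\Q$. Fix $\zeta=(-1)^q$.

A \emph{Seifert module} is a finite-dimensional rational vector space
$V=V_1\oplus\dots\oplus V_\mu$ with an endomorphism $s$. We write $\pi_i$ for the
projection onto $V_i$. Morphisms commute with $s$ and each $\pi_i$, and the
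category is denoted $\Sei$. A \emph{Seifert form} on $V$ is a non-singular
$\zeta$-symmetric bilinear form $\phi$ for which the $V_i$ are mutually
orthogonal and
\begin{equation}\label{adjoint}
\phi(sx,y)=\phi(x,(1-s)y).
\end{equation}
The usual Seifert matrix is the matrix of $\phi(sx,y)$, divided into blocks, and
it determines $\phi$ and $s$. Integral Seifert forms are defined likewise, with
$\phi$ unimodular.

A \emph{link module} is a left $R$-module presented by a square matrix $\sigma$
with $\epsilon(\sigma)$ invertible. These modules form a category $\Flk$. Let
$R_\Sigma$ be the universal localization of $R$ inverting all such matrices. The
dual of a link module $M$ is
\[
M^\wedge=\Ext^1_R(M,R)\cong\Hom_R(M,R_\Sigma/R),
\]
and is presented by the conjugate transpose of $\sigma$~\cite[\S2.3]{She06}. A
\emph{Blanchfield-Duval form} is a $(-\zeta)$-hermitian isomorphism
$\lambda:M\to M^\wedge$. We also regard it as a pairing $M\times M\to R_\Sigma/R$.

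The covering functor $B:\Sei\to\Flk$ is given by
\begin{equation}\label{defB}
B(V)=(R\otimes_\Q V)\big/\big\langle\,1\otimes(1-s)x+z_i\otimes sx\ :\
x\in V_i,\ 1\leq i\leq\mu\,\big\rangle .
\end{equation}

\subsection{The Witt group}
The Witt group of either category is the group of forms under orthogonal sum,
modulo those which have a subobject equal to its own orthogonal complement.

\begin{theorem}[Sheiham]\label{sheiham}
\leavevmode
\begin{enumerate}
\item The categories $\Sei$ and $\Flk$ are abelian. Their objects have finite
length and finite-dimensional endomorphism algebras.
\item In either category the Witt group is a direct sum, indexed by the simple
objects which admit a form. The summand of a simple object is the Witt group of
forms on direct sums of copies of it. The category of these forms is equivalent
to that of hermitian forms over its endomorphism algebra, a division algebra with
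involution.
\item The functor $B$ is exact and duality-preserving, and induces an isomorphism
of Witt groups. If $V$ is simple and admits a Seifert form then $B(V)$ is simple
in $\Flk$.
\end{enumerate}
\end{theorem}
\begin{proof}
See~\cite{She03} and \cite[\S3.2, \S3.3, Theorems 1.3 and 6.5]{She06}.
\end{proof}

\begin{notation}
We identify the two Witt groups by means of $B$ and denote them by $W$.
\end{notation}

A form is \emph{anisotropic} if it does not vanish identically on any non-zero
subobject.

\begin{lemma}\label{aniso}
In either category, every Witt class contains an anisotropic form, unique up to
isometry. This form is an orthogonal sum of forms on simple objects.
\end{lemma}
\begin{proof}
If a form vanishes on a subobject $N\neq0$ then the induced form on $N^\perp/N$
has the same Witt class and smaller length~\cite{QSS79}. This gives existence. In
an anisotropic form $N\cap N^\perp=0$ for every $N$, so every subobject is an
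orthogonal summand. By part 2 of Theorem~\ref{sheiham}, uniqueness now reduces to
Witt's decomposition theorem over division algebras of characteristic zero.
\end{proof}

\begin{notation}
For $\xi\in W$ let $(V_\xi,\phi_\xi)$ be the anisotropic Seifert form in $\xi$,
and let $(M_\xi,\lambda_\xi)$ be its image under $B$. The proof of
Lemma~\ref{aniso} shows that $\|\xi\|=\dim V_\xi$.
\end{notation}

\subsection{Automorphisms}
An automorphism $\alpha$ of $F$ extends to $R$, where it respects the involution
and the augmentation, and hence extends to $R_\Sigma$. If $M$ is an $R$-module,
let $\alpha_*M$ be the same vector space with $g\in F$ acting as
$\alpha^{-1}(g)$. A form $\lambda$ on $M$ gives a form $\alpha\circ\lambda$ on
$\alpha_*M$, and this defines an action of $\Aut(F)$ on $W$. If $\alpha$ is
conjugation by $g$ then $m\mapsto gm$ is an isometry $\alpha_*M\to M$. The action
therefore factors through $\Out(F)$.

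Let $\xi(L,\theta)\in W$ be the class of the rational Blanchfield-Duval form of
a $(2q-1)$-dimensional $F_\mu$-link. It is also the class of the Seifert form on
$H_q$ of any Seifert surface inducing $\theta$~\cite[\S5.1]{She06}. Replacing
$\theta$ by $\alpha\theta$ only renames the deck transformations of the free
cover, so
\[
\xi(L,\alpha\theta)=\alpha_*\xi(L,\theta).
\]
The following theorem and~(\ref{orbits}) contain all the topology we shall use.

\begin{theorem}[Ko, Mio, Duval, Sheiham]\label{topology}
If $q\geq2$ then $\xi:C_{2q-1}(F_\mu)\to W$ is injective. If $q\geq3$ then every
integral Seifert form is the form of a Seifert surface of a boundary link.
\end{theorem}
\begin{proof}
See~\cite{Ko87,Mio87,Duv86} and~\cite[Corollary 1.2]{She06}.
\end{proof}

Thus, for $q\geq2$, two boundary links are boundary cobordant if and only if
their classes in $W$ lie in the same $A_\mu$-orbit.

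\section{Pencils}\label{s:pencils}
The presentation~(\ref{defB}) is tied to the basis $z_1,\dots,z_\mu$. We
introduce a kind of presentation which can be followed through a change of basis.

\subsection{Definition}
Each edge of a graph will be taken with both orientations. We write $\bar e$ for
the reverse of an oriented edge $e$ and $o(e)$ for its origin. The edges
\emph{at} a vertex $v$ are those with origin $v$.

\begin{definition}
A \emph{marked graph} is a finite connected graph $G$ with labels $g_e\in F$,
such that $g_{\bar e}=g_e^{-1}$ and such that multiplying labels along closed
paths gives an isomorphism $\pi_1(G)\to F$.

A \emph{pencil} $\cP$ on $G$ consists of finite-dimensional rational vector
spaces $U_v$ for the vertices and $V_e=V_{\bar e}$ for the edges, with linear
maps $\iota_e:V_e\to U_{o(e)}$. It presents the $R$-module
\[
M(\cP)=\Big(\bigoplus_vR\otimes U_v\Big)\Big/
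\big\langle\,1\otimes\iota_e(x)-g_e\otimes\iota_{\bar e}(x)\ :\ x\in V_e\,\big\rangle .
\]
Write $U_e$ for the image of $\iota_e$. If $S$ is a set of edges at one vertex,
write $U_S=\sum_{e\in S}U_e$. The pencil is \emph{reduced} if
\begin{itemize}
\item[(R1)] every $\iota_e$ is injective, and
\item[(R2)] for every $e$, the space $U_{o(e)}$ is spanned by the $U_{e'}$ with
$e'$ at $o(e)$ and $e'\neq e$.
\end{itemize}
\end{definition}

We use three operations on marked graphs and their pencils.
\begin{itemize}
\item \emph{Relabelling.} Choose $h_v\in F$ for each vertex and replace $g_e$ by
$h_{o(e)}g_eh_{o(\bar e)}^{-1}$. The spaces and maps are unchanged.
\item \emph{Collapse.} Let $e$ join distinct vertices $v$ and $w$. Relabel so
that $g_e=1$, and contract $e$. Give the new vertex the pushout of
$U_v\leftarrow V_e\to U_w$.
\item \emph{Blow-up.} Divide the edges at $v$ into non-empty sets $S$ and $S^c$.
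Replace $v$ by two vertices, which carry these sets of edges and the spaces $U_S$
and $U_{S^c}$. Join them by a new edge $e_S$ with label $1$ and space
$U_S\cap U_{S^c}$.
\end{itemize}

\begin{lemma}\label{operations}
Each operation takes a reduced pencil to a reduced pencil presenting an
isomorphic module.
\end{lemma}
\begin{proof}
Relabelling replaces the generators $u\in U_v$ by $h_vu$. A collapse imposes the
relations belonging to $e$ on the generators. A blow-up is undone by collapsing
$e_S$, since $U_S+U_{S^c}=U_v$. So the module is unchanged in each case.
Condition (R1) is preserved, because a pushout of injective linear maps consists
of injective maps.

Consider (R2) after a collapse. Omit an edge $e'\neq e$ which was at $v$, say.
The edges at $w$ other than $\bar e$ span $U_w$, which contains the image of
$V_e$. This image and the edges at $v$ other than $e$ and $e'$ span $U_v$. So the
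remaining edges span the pushout.

Consider (R2) after a blow-up, at the vertex carrying $S$. If the new edge is
omitted there is nothing to prove. If $e'\in S$ is omitted, then
$U_S\subset U_v=U_{S\setminus e'}+U_{S^c}$, and therefore
$U_S=U_{S\setminus e'}+(U_S\cap U_{S^c})$.
\end{proof}

A marked graph with one vertex is the same thing as a set
$X=\{x_1^{\pm1},\dots,x_\mu^{\pm1}\}$, where $x_1,\dots,x_\mu$ is a basis of $F$.
In that case we identify edges with their labels and write $U$ for the vertex
space.

\begin{lemma}\label{rigid}
Let $\cP$ and $\cP'$ be reduced pencils on the same one-vertex marked graph $X$.
Then $U$ embeds in $M(\cP)$, and $U\cap aU=U_a$ for $a\in X$. Every $R$-module
map $f:M(\cP)\to M(\cP')$ satisfies $f(U)\subset U'$ and $f(U_a)\subset U'_a$.
\end{lemma}
\begin{proof}
As a vector space, $M=M(\cP)$ is obtained by placing a copy $gU$ of $U$ at each
vertex $g$ of the Cayley tree of $X$, and gluing $gU$ to $gaU$ along $V_a$. By
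(R1), adjoining one vertex to a subtree is a pushout of injections. Hence the
space glued from any subtree embeds in $M$, and in particular $U$ does.

Let $N_a$ be the sum of the $gU$ for which the reduced word $g$ begins with $a$,
and let $N_a^c$ be the sum of the other $gU$. Cutting the tree along the edge
from $1$ to $a$ gives $N_a\cap N_a^c=U_a$. Since
$U_a=aU_{a^{-1}}\subset U\cap aU\subset N_a^c\cap N_a$, we obtain $U\cap aU=U_a$.
Cutting along all the edges at $1$ gives $M/U=\bigoplus_aN_a/U_a$, and so
\begin{equation}\label{meet}
U=\bigcap_{a\in X}N_a^c .
\end{equation}
The same statements hold for $\cP'$.

By (R2) we have $U\subset\sum_{b\neq a}bU$ for every $a$. By induction, for each
$k\geq1$ the space $U$ lies in the sum of the $gU$ with $g$ a reduced word of
length $k$ not beginning with $a$. Choose $k$ so that
$f(U)\subset\sum_{|h|<k}hU'$. Then $f(U)$ lies in the sum of the spaces $ghU'$,
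and each product $gh$ has the same first letter as $g$. Thus
$f(U)\subset(N'_a)^c$ for every $a$, and $f(U)\subset U'$ by~(\ref{meet}).
Finally $f(U_a)\subset U'\cap aU'=U'_a$.
\end{proof}

\subsection{Length}
A \emph{rose} is a one-vertex marked graph up to relabelling, that is, up to
simultaneous conjugation. The standard rose is
$X_0=\{z_1^{\pm1},\dots,z_\mu^{\pm1}\}$. The group $\Out(F)$ acts transitively on
roses. The stabilizer of $X_0$ is the finite group of signed permutations of the
generators.

Two roses are \emph{neighbours} if they are collapses of the same two-vertex
marked graph. A rose counts as a neighbour of itself. Every neighbour of $X$ is
obtained by choosing $S\subset X$ and $a\in S$ with $a^{-1}\notin S$, blowing up
along $S$, and collapsing $a$. We denote the result by $X(S,a)$; it is the same
rose as $X(S^c,a^{-1})$. Explicitly, it consists of $a^{\pm1}$ and the elements
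\begin{equation}\label{whitehead}
t_b\,b\,t_{b^{-1}}^{-1}\quad(b\in X,\ b\neq a^{\pm1}),\qquad
\text{where } t_b=\begin{cases}a^{-1}&\text{if }b\in S,\\1&\text{if }b\notin S.\end{cases}
\end{equation}
For $X=X_0$ these substitutions are the \emph{Whitehead automorphisms}. They
include Nielsen's transformations, so any two roses are joined by a \emph{path},
meaning a sequence of successive neighbours.

Call an $R$-module \emph{admissible} if it is presented by a reduced pencil on
some rose. By Lemma~\ref{operations} it then has a reduced pencil on every rose.
By Lemma~\ref{rigid} the dimensions of the edge spaces depend only on the module
and the rose.

\begin{definition}
The \emph{length} of an admissible module $M$ with respect to the rose
$X=\{x_1^{\pm1},\dots,x_\mu^{\pm1}\}$ is $\|M\|_X=\sum_i\dim V_{x_i}$, computed
from a reduced pencil on $X$.
\end{definition}

Length is additive under direct sums, and $\|\alpha_*M\|_{\alpha X}=\|M\|_X$. For
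$S\subset X$ put
\[
c(S)=\dim(U_S\cap U_{S^c})=\dim U_S+\dim U_{S^c}-\dim U .
\]

\begin{proposition}\label{cut}
We have $\|M\|_{X(S,a)}=\|M\|_X+c(S)-\dim V_a$. Moreover $c(S)=c(S^c)$ and
$c(S\cap T)+c(S\cup T)\leq c(S)+c(T)$.
\end{proposition}
\begin{proof}
The blow-up creates an edge space of dimension $c(S)$ and the collapse removes
$V_a$. The resulting pencil is reduced by Lemma~\ref{operations}, so it computes
the length. Since $U_{S\cup T}=U_S+U_T$ and $U_{S\cap T}\subset U_S\cap U_T$, we
have $\dim U_{S\cap T}+\dim U_{S\cup T}\leq\dim U_S+\dim U_T$. Adding the same
inequality for $S^c$ and $T^c$ gives the last assertion.
\end{proof}

\begin{example}\label{words}
Let $w\neq1$ be conjugate to a cyclically reduced word $a_1\cdots a_m$ in $X$.
The permutation module $\Q[F/\langle w\rangle]$ has generators $u_j$
($j\in\Z/m$) and relations $u_{j-1}=a_ju_j$. This is a pencil in which each
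relation contributes one dimension to an edge space. The vector $u_j$ occurs once
in $U_{a_j^{-1}}$ and once in $U_{a_{j+1}}$. These two letters differ, so the
pencil is reduced. The length of the module is therefore the cyclic word length
$m$, which we denote by $\|w\|_X$.
\end{example}

\subsection{The pencil of a Seifert form}
By~(\ref{defB}), the module $B(V)$ is presented by the pencil on $X_0$ with
\begin{equation}\label{seifpencil}
U=V,\qquad V_{z_i}=V_i,\qquad\iota_{z_i}=(1-s)|_{V_i},\qquad
\iota_{z_i^{-1}}=-s|_{V_i}.
\end{equation}

\begin{proposition}\label{ranklength}
Let $\xi\in W$ and $\alpha\in\Aut(F)$. The pencil of $V_\xi$ is reduced and the
form $(M_\xi,\lambda_\xi)$ is anisotropic. Consequently
\[
M_{\alpha_*\xi}\cong\alpha_*M_\xi\qquad\text{and}\qquad
\|\alpha_*\xi\|=\|M_\xi\|_{\alpha^{-1}X_0}.
\]
\end{proposition}
\begin{proof}
Write $(V,\phi)$ for $(V_\xi,\phi_\xi)$. Suppose $x\in V_i$ satisfies $sx=0$ or
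$sx=x$. Then $\Q x$ is a submodule, and $\phi(x,x)=0$ by~(\ref{adjoint}). Hence
$x=0$, which proves (R1).

Suppose $y$ is orthogonal to $U_b$ for all $b\neq z_i$. Then $y$ is orthogonal to
$sV$, and to $V_j\subset(1-s)V_j+sV_j$ for each $j\neq i$. So $y\in V_i$ and
$(1-s)y=0$, whence $y=0$ by (R1). This proves (R2) for $z_i$. For $z_i^{-1}$
exchange $s$ and $1-s$.

By Lemma~\ref{rigid}, an endomorphism $f$ of $B(V)$ preserves $V$, and induces
maps $f_i:V_i\to V_i$ with $f(1-s)x=(1-s)f_ix$ and $fsx=sf_ix$ for $x\in V_i$.
Adding these equations gives $fx=f_ix$. So $f|_V$ is a morphism of Seifert
modules, and $B:\End V\to\End B(V)$ is bijective.

Now $B(V)$ is semi-simple by Theorem~\ref{sheiham} and Lemma~\ref{aniso}. Every
subobject is therefore the image of $B(p)$ for some $p\in\End V$. If
$\lambda_\xi$ vanishes on this subobject then $B(p^*\phi p)=0$. Since
$V^*\cong V$, it follows that $p^*\phi p=0$, and so $p=0$. Thus $\lambda_\xi$ is
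anisotropic.

The forms on $M_{\alpha_*\xi}$ and $\alpha_*M_\xi$ are now anisotropic
representatives of the same class, so they are isometric. Finally
$\|\alpha_*\xi\|=\dim V_{\alpha_*\xi}=\|\alpha_*M_\xi\|_{X_0}
=\|M_\xi\|_{\alpha^{-1}X_0}$.
\end{proof}

\section{Finiteness}\label{s:finite}
In this section we prove Theorem~\ref{finite} by the three steps listed in the
introduction.

\subsection{Step 1: Peak reduction}
Let $M$ be any admissible module, and write $f(X)=\|M\|_X$.

\begin{lemma}\label{peak}
Let $Y$ and $Y'$ be neighbours of $X$ with $f(Y)\leq f(X)$ and $f(Y')\leq f(X)$,
at least one inequality being strict. Then $Y$ and $Y'$ are joined by a path of
at most four steps on whose interior vertices $f<f(X)$.
\end{lemma}
\begin{proof}
Write $Y=X(S,a)$ and $Y'=X(T,b)$. The \emph{quadrants} are the intersections of
$S$ or $S^c$ with $T$ or $T^c$.

\smallskip\noindent\textbf{Case 1: some quadrant is empty.}
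After passing to complements we may assume $S\cap T=\emptyset$. Blow up along $S$
and then along $T$. This gives a reduced pencil on a graph $G$ with three
vertices: a vertex $v_S$ carrying $S$, a vertex $v_T$ carrying $T$, and a third
joined to these by $e_S$ and $e_T$. For the rest of this case edges are
unoriented.

Collapsing a maximal tree $\{e,e'\}$ of $G$ gives a rose. By
Lemma~\ref{operations}, the value of $f$ there is a constant minus
$\dim V_e+\dim V_{e'}$. Trees with a common edge give neighbouring roses. The
roses $X$, $Y$ and $Y'$ come from the trees $\{e_S,e_T\}$, $\{a,e_T\}$ and
$\{e_S,b\}$.

If $\{a,b\}$ is a maximal tree, it gives a common neighbour of $Y$ and $Y'$ at
which $f$ has the value $f(Y)+f(Y')-f(X)<f(X)$. Suppose it is not. The edge $a$
has exactly one end at $v_S$, and $b$ has exactly one end at $v_T$. So $a$ and
$b$, which may coincide, both join $v_S$ to $v_T$. Then $\{a,e_S\}$ and
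$\{b,e_T\}$ are maximal trees, and each gives a common neighbour of $Y$ and $Y'$.
The two values of $f$ have sum $f(Y)+f(Y')<2f(X)$, so one of them is less than
$f(X)$. In this case two steps suffice.

\smallskip\noindent\textbf{Case 2: no quadrant is empty.}
Say that $S\cap T$ is opposite to $S^c\cap T^c$, and $S\cap T^c$ to $S^c\cap T$.
By Proposition~\ref{cut}, opposite quadrants $Q$ and $Q'$ satisfy
\begin{equation}\label{quadrants}
c(Q)+c(Q')\leq c(S)+c(T)<\dim V_a+\dim V_b .
\end{equation}
We claim that some $x\in\{a^{\pm1},b^{\pm1}\}$ lies in a quadrant $Q$ with
$c(Q)<\dim V_x$.

If one of $a^{\pm1}$ and one of $b^{\pm1}$ lie in opposite quadrants, the claim
follows from~(\ref{quadrants}). Suppose this does not happen. If $a$ and $a^{-1}$
were on the same side of the partition $\{T,T^c\}$, the quadrants opposite to
theirs would make up the other side, which contains one of $b^{\pm1}$. So $a$ and
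$a^{-1}$ lie in opposite quadrants. Then $b$ and $b^{-1}$ lie in the remaining
two, one in each. Adding the two instances of~(\ref{quadrants}) proves the claim.

The quadrant $Q$ does not contain $x^{-1}$, so $Y''=X(Q,x)$ is defined, and
$f(Y'')<f(X)$. Moreover $Q$ is disjoint from $S$ or $S^c$, and from $T$ or $T^c$.
Apply Case 1 to the pair $Y,Y''$ and to the pair $Y'',Y'$, and join the two
paths.
\end{proof}

Call a finite sequence of numbers a \emph{valley} if it is first strictly
decreasing, then constant, and then strictly increasing. Any of the three parts
may be absent. No term of a valley exceeds the larger of its two ends.

\begin{theorem}[Peak reduction]\label{reduction}
Any two roses are joined by a path along which the values of $f$ form a valley.
\end{theorem}
\begin{proof}
Start with any path. A \emph{peak} is an interior vertex which, with its two
neighbours on the path, satisfies the hypothesis of Lemma~\ref{peak}. Let $h$ be
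the greatest value of $f$ at a peak, and use the lemma to bypass one peak of
value $h$. The vertices with $f>h$ keep their neighbours on the path, so no
higher peak is created. The number of vertices with $f=h$ decreases. Since $f$
takes non-negative integer values, repetition leads to a path with no peak. Its
values form a valley.
\end{proof}

We next restrict to $A_\mu$. Call a rose \emph{meridional} if it lies in the
$A_\mu$-orbit of $X_0$. The group $A_\mu$ acts simply transitively on these
roses. Put
\[
m(X)=\|z_1\|_X+\dots+\|z_\mu\|_X .
\]
Then $m(X)\geq\mu$, with equality exactly when each $z_i$ is conjugate to some
$x_i\in X$. In that case abelianization shows that the $x_i^{\pm1}$ are distinct,
so they exhaust $X$. Hence $m(X)=\mu$ if and only if $X$ is meridional.

\begin{corollary}\label{Areduction}
Any two classes in one $A_\mu$-orbit in $W$ are joined by a sequence of partial
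conjugations along which the ranks form a valley.
\end{corollary}
\begin{proof}
Let the classes be $\xi$ and $\alpha_*\xi$, and choose an integer $\kappa$
greater than both ranks. By Example~\ref{words}, the function
$f(X)=\kappa\,m(X)+\|M_\xi\|_X$ is the length of an admissible module. Join $X_0$
to $\alpha^{-1}X_0$ as in Theorem~\ref{reduction}. Along the path
$f<\kappa(\mu+1)$, so all its roses are meridional. They have the form
$\alpha_k^{-1}X_0$ with $\alpha_k\in A_\mu$, and by Proposition~\ref{ranklength}
the ranks of the classes $(\alpha_k)_*\xi$ form a valley.

It remains to identify the meridional neighbours of $X_0$. For the module
$\bigoplus_j\Q[F/\langle z_j\rangle]$ each edge space has dimension one, and
$c(S)$ counts the $j$ for which $S$ contains exactly one of $z_j^{\pm1}$. So
$X_0(S,z_i)$ is meridional exactly when
\begin{equation}\label{partial}
S=\{z_i\}\cup\{z_j^{\pm1}:j\in J\}
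\end{equation}
for some $J$ not containing $i$. By~(\ref{whitehead}) this rose is
$\tau_{i,J}^{-1}X_0$. Thus each $\alpha_{k+1}\alpha_k^{-1}$ is a partial
conjugation.
\end{proof}

\begin{caveat}
For words, peak reduction gives an algorithm at once, because there are finitely
many words of each length. For modules it does not. A finite-dimensional
representation of $F$ is admissible and has the same length with respect to every
rose, yet its orbit is often infinite. An example is the character with
$z_1\mapsto2$ and $z_i\mapsto1$ for $i>1$. The next step uses the fact that a
link module has a square presentation.
\end{caveat}

\subsection{Step 2: Heights}
Let $V$ be a Seifert module and put $s_i=s\pi_i$. For $d\geq1$ let
$Z=(Z_1,\dots,Z_\mu)$ be a tuple of $d\times d$ matrices of indeterminates.
Define
\[
\Delta_d(V)=\det\Big(1+\sum_{i=1}^\mu(Z_i^{\mathsf T}-1)\otimes s_i\Big).
\]
This is a rational polynomial in the entries of $Z$, of degree at most
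$d\dim V$. It takes the value $1$ at $(1,\dots,1)$. For $\alpha\in\Aut(F)$ write
$Z^\alpha$ for the tuple obtained by evaluating the words
$\alpha(z_1),\dots,\alpha(z_\mu)$ at $Z$.

\begin{lemma}\label{transform}
If $B(V')\cong\alpha_*B(V)$ then there are integers $k_i$ such that
\[
\Delta_d(V')(Z)=\prod_i(\det Z_i)^{k_i}\cdot\Delta_d(V)(Z^\alpha).
\]
\end{lemma}
\begin{proof}
Let $\mathcal O$ be the ring of rational polynomials in the entries of $Z$, with
each $\det Z_i$ inverted. The row vectors $\mathcal O^d$ form a right $R$-module
on which $z_i$ acts as $Z_i$. By~(\ref{defB}), the $\mathcal O$-module
$\mathcal O^d\otimes_RB(V')$ has a square presentation with determinant
$\Delta_d(V')(Z)$. The module $\alpha_*B(V)$ is presented by~(\ref{defB}) with
$\alpha(z_i)$ in place of $z_i$. So the same $\mathcal O$-module has a square
presentation with determinant $\Delta_d(V)(Z^\alpha)$.

Both determinants generate its zeroth Fitting ideal, so they differ by a unit.
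The polynomials $\det Z_i$ are irreducible, so every unit is a rational constant
times a product of their powers. Evaluation at $(1,\dots,1)$ shows that the
constant is $1$.
\end{proof}

\begin{lemma}\label{detect}
Fix the dimensions of $V_1,\dots,V_\mu$. There is an integer $d$ such that
$\Delta_d(V)$ determines the composition factors of $V$, with multiplicities.
\end{lemma}
\begin{proof}
We first show that $\Delta_d(V)$ determines $\tr(s_{i_1}\cdots s_{i_k})$ whenever
$1\leq k\leq d$. Substitute $Z_i^{\mathsf T}=1+tC_i$. The coefficient of $t^k$ in
$\log\Delta_d(V)$ is
\[
\frac{(-1)^{k-1}}{k}\sum_{j_1,\dots,j_k}
\tr(C_{j_1}\cdots C_{j_k})\,\tr(s_{j_1}\cdots s_{j_k}).
\]
Take $C_i$ to be the sum of the matrix units $E_{l,l+1}$ over those $l$ with
$i_l=i$, where indices are read modulo $k$. Then $\tr(C_{j_1}\cdots C_{j_k})$
counts the cyclic shifts which carry $(i_1,\dots,i_k)$ to $(j_1,\dots,j_k)$. The
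coefficient is therefore $(-1)^{k-1}\tr(s_{i_1}\cdots s_{i_k})$.

For two module structures $s$ and $s'$ on $V_1\oplus\dots\oplus V_\mu$, the
differences $\tr(s_{i_1}\cdots s_{i_k})-\tr(s'_{i_1}\cdots s'_{i_k})$ are
polynomials in the entries of $s$ and $s'$. By Hilbert's basis theorem, finitely
many of them generate the same ideal as all of them. So for some $d$, the
polynomial $\Delta_d(V)$ determines the traces of words of every length.

The algebra generated by $s$ and the $\pi_i$ is spanned by the $\pi_i$ and the
products $\pi_js_{i_1}\cdots s_{i_k}$. Such a product has trace
$\tr(s_{i_1}\cdots s_{i_k})$ if $j=i_k$, and trace zero otherwise. Thus the
character of $V$ is determined. In characteristic zero the character determines
the composition factors~\cite[Ch.~XVII, \S3]{Lan93}.
\end{proof}

\begin{proposition}\label{finitemodules}
Let $\xi\in W$ and $N\in\Z$. The modules $\alpha_*M_\xi$ with $\alpha\in\Aut(F)$
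and $\|\alpha_*\xi\|\leq N$ fall into finitely many isomorphism classes.
\end{proposition}
\begin{proof}
Put $V=V_\xi$ and $V'=V_{\alpha_*\xi}$. Then $V'$ is semi-simple of dimension at
most $N$, and $B(V')\cong\alpha_*B(V)$ by Proposition~\ref{ranklength}. There are
finitely many possibilities for the dimensions of the $V'_i$. By
Lemma~\ref{detect} it suffices to show, for each $d$, that only finitely many
polynomials $\Delta_d(V')$ occur.

For a polynomial $p$ in the entries of $Z$ define the \emph{height}
\[
H(p)=\max\{\,|p(Z)|\ :\ Z\in U(d)^\mu\,\}.
\]
The unitary group $U(d)$ is Zariski dense in the complex $d\times d$ matrices. So
$H$ is a norm on the finite-dimensional space of polynomials of degree at most
$dN$. The map $Z\mapsto Z^\alpha$ is a bijection of $U(d)^\mu=\Hom(F,U(d))$, and
$|\det Z_i|=1$ on this set. Lemma~\ref{transform} therefore gives
\[
H(\Delta_d(V'))=H(\Delta_d(V)).
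\]

Choose an integer $D>0$ such that $D\Delta_d(V)$ has integer coefficients. The
entries of $Z^\alpha$ are integer polynomials in the entries of $Z$ and the
$(\det Z_i)^{-1}$. By Lemma~\ref{transform}, the product of $D\Delta_d(V')$ with
some power of $\prod_i\det Z_i$ has integer coefficients. This power is a
primitive polynomial, so $D\Delta_d(V')$ has integer coefficients by Gauss's
lemma.

The polynomials $\Delta_d(V')$ thus lie in a bounded subset of a fixed lattice,
and such a subset is finite.
\end{proof}

\subsection{Step 3: Forms on a fixed module}
Fix $\xi\in W$ and write $(M,\lambda)=(M_\xi,\lambda_\xi)$. Let
\[
\Gamma=\{\alpha\in\Aut(F):\alpha_*M\cong M\}.
\]

\begin{lemma}\label{fg}
The group $\Gamma$ is finitely generated.
\end{lemma}
\begin{proof}
Consider the graph whose vertices are the roses $X$ with $\|M\|_X\leq\|\xi\|$,
with neighbours joined by edges. It is locally finite, and it is connected by
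Theorem~\ref{reduction}. The image of $\Gamma$ in $\Out(F)$ acts on it with
finite vertex stabilizers. If $\alpha_*M\cong\beta_*M$ then $\beta^{-1}\alpha$
lies in $\Gamma$ and carries $\alpha^{-1}X_0$ to $\beta^{-1}X_0$. So there are
finitely many orbits of vertices, by Propositions~\ref{ranklength}
and~\ref{finitemodules}. Hence the image of $\Gamma$ is finitely generated. The
kernel is the group of inner automorphisms, which is finitely generated too.
\end{proof}

\begin{proposition}\label{finiteforms}
The $\Gamma$-orbit of $\xi$ is finite.
\end{proposition}
\begin{proof}
The algebra $E=\End M$ is finite-dimensional and semi-simple. It has an
involution defined by $\lambda(ex,y)=\lambda(x,\bar ey)$. Its centre $K$ is a
finite product of number fields.

Let $\widetilde\Gamma$ be the group of pairs $\gamma=(\alpha,u)$, where
$\alpha\in\Aut(F)$ and $u:M\to M$ is a $\Q$-linear bijection with
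$u(gx)=\alpha(g)u(x)$ for all $g\in F$. It maps onto $\Gamma$ with kernel
$E^\times$. It acts on the forms on $M$ by
\[
(\gamma\lambda)(x,y)=\alpha\big(\lambda(u^{-1}x,u^{-1}y)\big),
\]
and $(M,\gamma\lambda)$ represents $\alpha_*\xi$.

Conjugation by $u$ is an automorphism of $E$, whose restriction to $K$ depends
only on $\alpha$. Since $K$ has finitely many automorphisms, the subgroup
$\Gamma_0\subset\Gamma$ acting trivially on $K$ has finite index. It is finitely
generated by Lemma~\ref{fg}. Let $\widetilde\Gamma_0$ consist of the pairs in
which $u$ commutes with $E$. By the Skolem-Noether theorem, applied to each
simple factor of $E$, the group $\widetilde\Gamma_0$ maps onto $\Gamma_0$. The
kernel is $K^\times$.

Let $\gamma\in\widetilde\Gamma_0$. Since the forms are non-singular, there is a
unique $k_\gamma\in E^\times$ with $(\gamma\lambda)(x,y)=\lambda(k_\gamma x,y)$.
Both forms are $(-\zeta)$-hermitian, so $\bar k_\gamma=k_\gamma$. Because $u$
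commutes with $E$, they induce the same involution on $E$. Hence
\[
\lambda(k_\gamma ex,y)=\lambda(k_\gamma x,\bar ey)=\lambda(ek_\gamma x,y)
\qquad(e\in E),
\]
and $k_\gamma\in K$. For the same reason
$k_{\gamma'\gamma}=k_{\gamma'}k_\gamma$. If $\gamma=(1,u)$ with $u\in K^\times$
then $k_\gamma=(u\bar u)^{-1}$. We obtain a homomorphism
\[
\Gamma_0\longrightarrow
\frac{\{k\in K^\times:\bar k=k\}}{\{u\bar u:u\in K^\times\}}.
\]
Its kernel preserves the isometry class of $(M,\lambda)$, and so fixes $\xi$. The
target is an abelian group in which every square is trivial. Since $\Gamma_0$ is
finitely generated, the image is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{finite}]
By Proposition~\ref{finitemodules}, the automorphisms $\alpha$ with
$\|\alpha_*\xi\|\leq N$ lie in finitely many cosets $\beta\Gamma$. By
Proposition~\ref{finiteforms}, each coset contributes finitely many classes.
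\end{proof}

\section{The classification}\label{s:class}
\subsection{Computing in the Witt group}
An element of $W$ is given to an algorithm as a rational Seifert form.

\begin{lemma}\label{compute}
There are algorithms to decide whether two elements of $W$ are equal, to compute
$(V_\xi,\phi_\xi)$ and hence $\|\xi\|$, and to compute $\alpha_*\xi$ from
$\alpha$ and $\xi$.
\end{lemma}
\begin{proof}
The first is Sheiham's algorithm~\cite{She03}. It converts a Seifert form into
finitely many hermitian forms over division algebras, as in part 2 of
Theorem~\ref{sheiham}, and decides which of these are Witt trivial. (For the
underlying computations in $\Q$-algebras see also~\cite{Ron92}.)

To compute $V_\xi$ it suffices to decide whether such a hermitian form is
isotropic. If it is, one finds an isotropic vector by search, splits off a
hyperbolic plane, and repeats. A form of dimension one is anisotropic. A form of
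dimension two is isotropic exactly when it is Witt trivial. In dimension at least
three, the isotropic lines are the rational points of a projective variety over a
number field, the fixed field of the involution on the centre. This variety is
homogeneous under the identity component of the isometry group. Projective
homogeneous varieties of connected linear groups satisfy the Hasse
principle~\cite{Har68}; see also~\cite[Ch.~10]{Sch85}. So we may search
simultaneously for an isotropic vector and for a completion over which the
variety has no point. At a finite place the absence of points is visible modulo a
power of the prime, and at a real place it is decidable by Tarski's theorem. One
of the two searches terminates.

For generators of $A_\mu$, Ko~\cite{Ko87} gave explicit formulae for the action
on Seifert matrices. For arbitrary $\alpha$ one can proceed as follows. By
Proposition~\ref{ranklength} some Seifert form has image under $B$ isometric to
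$(\alpha_*M_\xi,\alpha\circ\lambda_\xi)$. The modules concerned, their duals and
their forms are all given by explicit matrices over $R$~\cite[\S5.1]{She06}. An
isometry is certified by finitely many further matrices, namely chain maps
between the presentations and chain homotopies, subject to matrix equations over
$R$. Enumerate Seifert forms and certificates until the equations hold.
\end{proof}

\subsection{Proof of Theorems~\ref{main} and~\ref{invariant}}
The set $\Min(L)$ is finite by Theorem~\ref{finite}. It is a non-empty subset of
the $A_\mu$-orbit of $\xi(L,\theta)$, and depends only on that orbit. So
by~(\ref{orbits}) and Theorem~\ref{topology}, the sets $\Min(L)$ and $\Min(L')$
are equal if the links are boundary cobordant and disjoint if they are not.

A valley whose last term is smaller than its first begins with a strict decrease.
A valley whose two ends have the least possible value is constant. Part 2 of
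Theorem~\ref{invariant} therefore follows from Corollary~\ref{Areduction}.

We can now compute $\Min(L)$, using Lemma~\ref{compute}.
\begin{enumerate}
\item Begin with the class of the given Seifert form. As long as one of the
finitely many partial conjugations lowers the rank, apply it. By part 2 the
process ends at an element of $\Min(L)$.
\item Start a list with this element. Apply every partial conjugation to every
class on the list, and append each new class of the same rank. The list stops
growing because $\Min(L)$ is finite. By part 2 it is then equal to $\Min(L)$.
\end{enumerate}
This proves part 1. Comparing the lists for $L$ and $L'$ proves
Theorem~\ref{main}.

For part 3, the Seifert form of any Seifert surface of a link boundary cobordant
to $L$ represents a class in the orbit. So the $q$th Betti number of the surface
is at least the minimal rank. Conversely, choose $\theta$ with
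$\xi(L,\theta)\in\Min(L)$, and let $V_\Z$ be an integral Seifert form for
$(L,\theta)$. Suppose the form vanishes on a non-zero submodule of
$\Q\otimes V_\Z$. The intersection $N$ of this submodule with $V_\Z$ is a direct
summand as an abelian group. Hence $N^\perp/N$ is a smaller integral Seifert form
in the same Witt class. Repetition leads to an integral form of rank
$\|\xi(L,\theta)\|$. By Theorem~\ref{topology} it belongs to a Seifert surface of
an $F_\mu$-link cobordant to $(L,\theta)$.\qed

\medskip
Once the anisotropic form $V=V_\xi$ is known, the test for minimality is linear
algebra. Let $J'$ be the complement of $J\cup\{i\}$ and put
$V_J=\bigoplus_{j\in J}V_j$. Proposition~\ref{cut}, applied
to~(\ref{seifpencil}) and~(\ref{partial}), shows that $\tau_{i,J}$ changes the
rank by
\begin{equation}\label{change}
\dim\Big(\big((1-s)V_i+V_J+sV_J\big)\cap\big(sV_i+V_{J'}+sV_{J'}\big)\Big)-\dim V_i .
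\end{equation}

\begin{example}
The worked example in~\cite[\S4.3]{She06} leads to a form on a simple Seifert
module with $V_1=V_2=\Q^2$ and
\[
s=\begin{pmatrix}r&-1\\1&r\end{pmatrix},\qquad
r=\begin{pmatrix}1&-1\\1&0\end{pmatrix}.
\]
Let $L$ be a link with this form together with a split trivial third component,
so that $V_3=0$, and let $\xi$ be its class. The partial conjugations
$\tau_{1,J}$ and $\tau_{2,J}$ agree with inner automorphisms on
$\langle z_1,z_2\rangle$, so they fix $\xi$. The same is true of
$\tau_{3,\{1,2\}}$. Since $V_1+sV_1=V_2+sV_2=V$, formula~(\ref{change}) shows
that $\tau_{3,\{1\}}$ and $\tau_{3,\{2\}}$ raise the rank from $4$ to $8$. Hence
$\Min(L)=\{\xi\}$. A boundary link is boundary cobordant to $L$ exactly when the
descent in step 1 ends at $\xi$.
\end{example}

\subsection{Other groups of automorphisms}
\begin{theorem}\label{general}
Let $\xi,\xi'\in W$, and let $w_1,\dots,w_k$ and $w'_1,\dots,w'_k$ be non-trivial
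conjugacy classes in $F$, where $k\geq0$. There is an algorithm to decide whether
some $\alpha\in\Out(F)$ satisfies $\alpha_*\xi=\xi'$ and $\alpha(w_j)=w'_j$ for
all $j$.
\end{theorem}
\begin{proof}
Define the size of a tuple $(\xi,w_1,\dots,w_k)$ to be
$\|\xi\|+\sum_j\|w_j\|_{X_0}$. Let $N$ be the larger size of the two given
tuples. Starting from the first tuple, repeatedly apply Whitehead automorphisms,
their inverses and signed permutations, keeping each new tuple of size at most
$N$. This is effective by Lemma~\ref{compute}, and it terminates by
Theorem~\ref{finite}.

Suppose $\alpha$ exists. Apply Theorem~\ref{reduction} to the module
$M_\xi\oplus\bigoplus_j\Q[F/\langle w_j\rangle]$ and the roses $X_0$ and
$\alpha^{-1}X_0$. The resulting path expresses $\alpha$ as a product of the
automorphisms above, with every intermediate tuple of size at most $N$. So the
second tuple is reached if and only if $\alpha$ exists.
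\end{proof}

\begin{remark}
Cochran and Orr~\cite{CO94} reduce the cobordism classification of
high-dimensional homology boundary links with a fixed pattern $(w_1,\dots,w_\mu)$
to an orbit problem of this kind. The group which acts consists of the
automorphisms preserving the conjugacy class of each $w_j$.
\end{remark}

\section{Stabilizers and orbits}\label{s:structure}
We prove Theorem~\ref{structure}. By Theorem~\ref{topology} we may work with
$\xi=\xi(L,\theta)$ in place of $[L,\theta]$.

\subsection{Stabilizers}
Stabilizers of points in one orbit are conjugate, so assume that $\xi\in\Min(L)$.
Let $\mathcal X$ be the graph of meridional roses $X$ with
$\|M_\xi\|_X=\|\xi\|$, with neighbours joined by edges. Attach a $2$-cell along
each closed path of at most six steps. The resulting complex is locally finite,
and it is connected by the proof of Corollary~\ref{Areduction}. The stabilizer of
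$\xi$ acts freely on its vertices, with one orbit for each element of the finite
set $\Min(L)$. It therefore suffices to show that the complex is simply
connected.

Put $p(X)=\sum_{i<j}\|z_iz_j\|_X$. We claim that $X_0$ is the only meridional
rose at which $p$ is least. In the Cayley tree of a meridional rose, each $z_i$
translates an axis by one step, and different axes have no common edge. Hence
$\|z_iz_j\|_X=2+2\delta_{ij}$, where $\delta_{ij}$ is the distance between the
two axes. If every $\delta_{ij}$ is zero then the axes have a common vertex, by
Helly's property for subtrees. The basis is then simultaneously conjugate to
$z_1,\dots,z_\mu$, which proves the claim.

Now take a closed path in $\mathcal X$ based at $X_0$. Choose an integer $\kappa$
greater than $\|\xi\|$ and greater than every value of $p$ on the path. Put
\[
f(X)=\kappa^2m(X)+\kappa\|M_\xi\|_X+p(X).
\]
This is the length of an admissible module. On the path
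$f<\kappa^2\mu+\kappa(\|\xi\|+1)$. Any rose satisfying this inequality is
meridional and has $\|M_\xi\|_X\leq\|\xi\|$, so it belongs to $\mathcal X$.

Remove the peaks of the path as in the proof of Theorem~\ref{reduction}. The
maximum of $f$ never increases, so the path stays in $\mathcal X$. Each
modification replaces two steps by at most four, so it is a homotopy across a
$2$-cell. At the end $f\leq f(X_0)$ along the whole path, and by the claim the
path is constant. This proves part 1.\qed

\subsection{Finite orbits}
The class of a split union of knots is a sum of classes whose Seifert forms have
$V=V_j$ for a single $j$. The Blanchfield-Duval form of such a summand is induced
from $\Q[z_j^{\pm1}]$. An element of $A_\mu$ agrees with an inner automorphism on
$\langle z_j\rangle$, so it fixes each summand. With~(\ref{orbits}) this proves
the first sentence of part 2.

Conversely, suppose the orbit of $\xi$ is finite, and write $V=V_\xi$. We show
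first that $\Delta_d(V)$ is unchanged when any one matrix $Z_j$ is conjugated.

Let $F'$ be the subgroup generated by the $z_i$ with $i\neq j$. For $w\in F'$
there is an automorphism which sends $z_j$ to $wz_jw^{-1}$ and fixes $F'$. The
elements $w$ for which it fixes $\xi$ form a subgroup $F''$ of finite index in
$F'$. For $w\in F''$, Proposition~\ref{ranklength} and Lemma~\ref{transform} give
\begin{equation}\label{separate}
\Delta_d(V)(Z_1,\dots,gZ_jg^{-1},\dots,Z_\mu)=\Delta_d(V)(Z_1,\dots,Z_\mu)
\end{equation}
with $g=w(Z)$. The exponents $k_i$ of that lemma vanish here, as one sees by
restricting to scalar matrices.

Choose the matrices $Z_i$ with $i\neq j$ to have complex entries which are
algebraically independent over $\Q$. Each generates a Zariski dense subgroup of a
maximal torus. Since $\mu\geq3$ there are at least two of these tori, and two
maximal tori in general position generate $\GL_d(\C)$. So the image of $F'$ is
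Zariski dense. Since $\GL_d$ is connected, the image of $F''$ is dense as well.
Thus~(\ref{separate}) holds for all $g$ and $Z_j$. It is an identity with
rational coefficients, so it holds for all values of the other matrices too.

On diagonal matrices $\Delta_d(V)$ is a product of $d$ values of $\Delta_1(V)$.
Take $d=2$ and $Z_i=\operatorname{diag}(t_i,1)$, and exchange the two entries of
$Z_j$. Then~(\ref{separate}) reads
\[
\Delta_1(V)(t_1,\dots,t_\mu)=
\Delta_1(V)(t_1,\dots,t_{j-1},1,t_{j+1},\dots,t_\mu)\cdot
\Delta_1(V)(1,\dots,t_j,\dots,1).
\]
Applying this for each $j$ in turn gives
\[
\Delta_1(V)=\prod_j\det\big(1+(t_j-1)\pi_js\pi_j\big)=\Delta_1(V^0),
\]
where $V^0$ denotes $V$ with $s$ replaced by $\sum_j\pi_js\pi_j$. The polynomials
$\Delta_d(V)$ and $\Delta_d(V^0)$ now agree on diagonal matrices, and both
satisfy~(\ref{separate}) for every $j$. Diagonalizable matrices are dense, so the
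polynomials are equal.

By Lemma~\ref{detect}, the modules $V$ and $V^0$ have the same composition
factors. On each of these $s$ commutes with every $\pi_j$. Since $V$ is
semi-simple, the same holds on $V$. Thus $V=V^0$.

The functor $V\mapsto V^0$ is exact and preserves forms, so it induces an
endomorphism of $W$. It takes a Seifert form for $L$ to a Seifert form for the
split union of the components of $L$. We have shown that it fixes $\xi$. By
Theorem~\ref{topology}, the link $L$ is boundary cobordant to that split union.
This completes the proof of Theorem~\ref{structure}.\qed

\begin{thebibliography}{99}
\bibitem{CS80} S.~E. Cappell and J.~L. Shaneson, Link cobordism,
\emph{Comment. Math. Helv.} 55 (1980), 20--49.
\bibitem{CO94} T.~D. Cochran and K.~E. Orr, Homology boundary links and
Blanchfield forms: concordance classification and new tangle-theoretic
constructions, \emph{Topology} 33 (1994), 397--427.
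\bibitem{CV86} M.~Culler and K.~Vogtmann, Moduli of graphs and automorphisms of
free groups, \emph{Invent. Math.} 84 (1986), 91--119.
\bibitem{Duv86} J.~Duval, Forme de Blanchfield et cobordisme d'entrelacs bords,
\emph{Comment. Math. Helv.} 61 (1986), 617--635.
\bibitem{Far91} M.~Farber, Hermitian forms on link modules,
\emph{Comment. Math. Helv.} 66 (1991), 189--236.
\bibitem{Far92} M.~Farber, Noncommutative rational functions and boundary links,
\emph{Math. Ann.} 293 (1992), 543--568.
\bibitem{Fri05} S.~Friedl, Link concordance, boundary link concordance and
eta-invariants, \emph{Math. Proc. Cambridge Philos. Soc.} 138 (2005), 437--460;
cited from arXiv:math/0306149.
\bibitem{Ger84} S.~M. Gersten, On Whitehead's algorithm,
\emph{Bull. Amer. Math. Soc.} 10 (1984), 281--284.
\bibitem{Har68} G.~Harder, Bericht \"uber neuere Resultate der Galoiskohomologie
halbeinfacher Gruppen, \emph{Jber. Deutsch. Math.-Verein.} 70 (1968), 182--216.
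\bibitem{HL74} P.~J. Higgins and R.~C. Lyndon, Equivalence of elements under
automorphisms of a free group, \emph{J. London Math. Soc.} (2) 8 (1974), 254--258.
\bibitem{KV17} I.~Klep and J.~Vol\v ci\v c, Free loci of matrix pencils and
domains of noncommutative rational functions, \emph{Comment. Math. Helv.} 92
(2017), 105--130.
\bibitem{Ko87} K.~H. Ko, Seifert matrices and boundary link cobordisms,
\emph{Trans. Amer. Math. Soc.} 299 (1987), 657--681.
\bibitem{Lan93} S.~Lang, \emph{Algebra}, third edition, Addison-Wesley, 1993.
\bibitem{Lev69} J.~Levine, Knot cobordism groups in codimension two,
\emph{Comment. Math. Helv.} 44 (1969), 229--244.
\bibitem{Lev69B} J.~Levine, Invariants of knot cobordism, \emph{Invent. Math.} 8
(1969), 98--110.
\bibitem{Lev07} J.~Levine, Concordance of boundary links,
\emph{J. Knot Theory Ramifications} 16 (2007), 1111--1120.
\bibitem{McC75} J.~McCool, Some finitely presented subgroups of the automorphism
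group of a free group, \emph{J. Algebra} 35 (1975), 205--213.
\bibitem{Mio87} W.~Mio, On boundary-link cobordism,
\emph{Math. Proc. Cambridge Philos. Soc.} 101 (1987), 259--266.
\bibitem{QSS79} H.-G. Quebbemann, W.~Scharlau and M.~Schulte, Quadratic and
hermitian forms in additive and abelian categories, \emph{J. Algebra} 59 (1979),
264--289.
\bibitem{Ron92} L.~R\'onyai, Algorithmic properties of maximal orders in simple
algebras over $\Q$, \emph{Comput. Complexity} 2 (1992), 225--243.
\bibitem{Sch85} W.~Scharlau, \emph{Quadratic and Hermitian Forms}, Springer, 1985.
\bibitem{She03} D.~Sheiham, Invariants of boundary link cobordism,
\emph{Mem. Amer. Math. Soc.} 165 (2003), no.~784.
\bibitem{She06} D.~Sheiham, Invariants of boundary link cobordism II. The
Blanchfield-Duval form, in \emph{Noncommutative Localization in Algebra and
Topology}, London Math. Soc. Lecture Note Ser. 330, Cambridge University Press,
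2006, 143--219.
\bibitem{ST26} Y.~Shomroni and N.~Ta Shma, Probabilistic Hanna Neumann
conjectures, arXiv:2601.00053.
\bibitem{Sta83} J.~R. Stallings, Topology of finite graphs, \emph{Invent. Math.}
71 (1983), 551--565.
\bibitem{Whi36} J.~H.~C. Whitehead, On equivalent sets of elements in a free
group, \emph{Ann. of Math.} 37 (1936), 782--800.
\end{thebibliography}
\end{document}
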